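\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sr}{\mathsf{s}}
\newcommand{\tmix}{t^{N,k}_{\mathrm{mix}}}
\newcommand{\TV}[1]{\lVert #1\rVert_{\mathrm{TV}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Mixing times for the ASEP on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; secondary 60J27}
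\keywords{Asymmetric simple exclusion process, mixing times, KPZ universality class, affine permutations, second class particles}

\begin{document}

\begin{abstract}
We consider the asymmetric simple exclusion process (ASEP) with $k$ particles on a circle of length $N$, with clockwise jumps at rate $1$ and counterclockwise jumps at rate $q$. For every $q\in[0,1)$ and all $k$, we prove that the mixing time has order $N^2\min(k,N-k)^{-1/2}$ and that there is no cutoff. This settles conjectures of Lacoin and Peres, which Schmid and Sly had proved for $q=0$. We also obtain the sharp dependence on $q$ when the asymmetry vanishes, down to a logarithmic factor from the expected crossover to diffusive behavior. The proof writes the dynamics as a random arrangement of lines which exchange particles when they cross. It uses neither exact transition formulas nor a scaling limit of the dynamics.
\end{abstract}

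\maketitle

\section{Introduction}\label{sec:Intro}

The asymmetric simple exclusion process (ASEP) on the circle is a basic example of a non-reversible particle system. Its stationary distribution is uniform whatever the drift, but the drift is expected to speed up the convergence to equilibrium by a power of the number of particles. Schmid and Sly \cite{SS} confirmed this when the particles move in one direction only. They found a mixing time of order $N^2\min(k,N-k)^{-1/2}$ for $k$ particles on $N$ sites, and ruled out cutoff. Their proof is built on last passage percolation, which is no longer available once the particles can jump both ways. In this article, we prove the same result for every nonzero drift.

\subsection{Model and results}\label{sec:Model}

Let $\Z_N:=\Z/N\Z$ with $N\geq3$, let $[n]:=\{1,\dots,n\}$, and fix $q\in[0,1)$. For $k\in[N-1]$, let $\Omega_{N,k}$ be the set of all $\eta\in\{0,1\}^{\Z_N}$ with $\sum_x\eta(x)=k$. Sites with value $1$ are \textbf{occupied} by a particle. The other sites are \textbf{vacant}, and are said to carry a hole. The ASEP on the circle is the Markov chain on $\Omega_{N,k}$ generated by
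\[
\mathcal{L}f(\eta)=\sum_{x\in\Z_N}\Big(\eta(x)(1-\eta(x+1))+q\,\eta(x+1)(1-\eta(x))\Big)\big[f(\eta^{x,x+1})-f(\eta)\big],
\]
where $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. We write $P_t$ for its transition kernel and $\mu_{N,k}$ for the uniform distribution on $\Omega_{N,k}$, which is stationary. Set
\[
d(t):=\max_{\eta}\TV{P_t(\eta,\cdot)-\mu_{N,k}},\qquad
\bar d(t):=\max_{\eta,\eta'}\TV{P_t(\eta,\cdot)-P_t(\eta',\cdot)},
\]
so that $d\leq\bar d$. The $\boldsymbol{\varepsilon}$\textbf{-mixing time} is $\tmix(\varepsilon):=\inf\{t\geq0\colon d(t)<\varepsilon\}$. A sequence $k=k(N)$ has \textbf{cutoff} if $\tmix(1-\varepsilon)/\tmix(\varepsilon)\to1$ for every $\varepsilon\in(0,1)$. Our main result is the following.

\begin{theorem}\label{thm:Main}
Let $q\in[0,1)$ and $\varepsilon\in(0,1)$. There are constants $C_1,C_2,N_0>0$, depending only on $q$ and $\varepsilon$, such that for all $N\geq N_0$ and all $k\in[N-1]$,
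\begin{equation}\label{eq:Main}
C_1\leq\frac{\tmix(\varepsilon)}{N^2\min(k,N-k)^{-1/2}}\leq C_2 .
\end{equation}
Moreover, no sequence $k=k(N)$ has cutoff, since
\begin{equation}\label{eq:NoCutoff}
\lim_{\varepsilon\to0}\,\limsup_{N\to\infty}\,\max_{k\in[N-1]}\frac{\tmix(1-\varepsilon)}{\tmix(1/4)}=0 .
\end{equation}
\end{theorem}

After a linear time change, Theorem~\ref{thm:Main} is the conjecture of Lacoin stated in \cite[Conjecture~1.3]{SS}. The case $k=N/2$ is attributed there to Peres.

Exchanging particles with holes and reflecting the circle turns $k$ into $N-k$. We therefore assume $k\leq N/2$ from now on, and set
\[
t_*:=\frac{N^2}{(1-q)\sqrt{k}} .
\]
For bounded $k$, Theorem~\ref{thm:Main} follows from standard tools. For large $k$, it comes from the next theorem, in which $q$ may depend on $N$ and $k$.

\begin{theorem}\label{thm:Uniform}
There is an absolute constant $C$, and for every $\delta\in(0,1]$ some $k_0=k_0(\delta)$, with the following property. If $k_0\leq k\leq N/2$ and
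\begin{equation}\label{eq:Asym}
(1-q)\sqrt{k}\geq2\log k ,
\end{equation}
then
\[
1-C\sqrt{\delta}\;\leq\; d(\delta t_*)\;\leq\;\bar d(\delta t_*)\;\leq\;1-\exp(-C\delta^{-2}) .
\]
\end{theorem}

Thus the mixing time has order $t_*$ throughout the range \eqref{eq:Asym}. Note that $t_*$ reaches the diffusive scale $N^2$ when $(1-q)\sqrt k$ is of order one.

The function $\bar d$ is submultiplicative, and $e^{t\operatorname{Re}\lambda}\leq2d(t)$ for every eigenvalue $\lambda\neq0$ of $\mathcal L$; see \cite[Chapters 4 and 12]{LP}. Taking $\delta=1$, we obtain a bound on the spectral gap.

\begin{corollary}\label{cor:Gap}
There are absolute constants $c,k_0>0$ such that, if $k_0\leq k\leq N/2$ and \eqref{eq:Asym} holds, then $d(t)\leq2\exp(-ct/t_*)$ for all $t\geq0$, and every nonzero eigenvalue of $\mathcal L$ has real part at most $-c(1-q)\sqrt{k}N^{-2}$.
\end{corollary}

\subsection{Related work}\label{sec:Related}

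At positive density, the time scale $N^{3/2}$ goes back to Bethe ansatz computations of the spectral gap by Gwa and Spohn \cite{GS} and by Kim \cite{Kim}. For $q=0$, the order of the mixing time and the absence of cutoff are the main result of \cite{SS}. For $q\in(0,1)$, the earlier upper bounds known to us see only the symmetric part of the generator. They are of order $N^3$ by Fill \cite{Fill}, and of order $N^2\log N$ by the logarithmic Sobolev inequality of Lee and Yau \cite{LY}. Recently, Aggarwal, Corwin and Schmid \cite{ACS} proved that the height function of the ASEP on the circle converges to the periodic KPZ fixed point of \cite{BLL}. That limit concerns rescaled height functions rather than total variation, and the mixing time is listed in \cite{ACS} as an open direction. In contrast to Theorem~\ref{thm:Main}, cutoff holds for the symmetric process on the circle \cite{Lac} and for the ASEP on a segment \cite{BN,LL}. For open boundaries, see \cite{FS,GNS}.

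Several of our tools have a history. The link between the ASEP and Hecke algebras is developed in \cite{ADHR,BoBu,Buf}, and Bufetov and Nejjar \cite{BN} applied it to mixing on the segment. The random walk on affine permutations which we use was studied by Lam \cite{Lam} for $q=0$, and by Bufetov and Pahuja \cite{BP} for general $q$. They consider fixed $N$ as time tends to infinity, whereas we need estimates at times of order $t_*$.

For $q=0$, variational formulas for the height function are classical \cite{Sep}. For $q>0$, approximate last passage representations play a central role in the work of Aggarwal, Corwin and Hegde \cite{ACH}. Our approximate formula comes from a duality, Lemma~\ref{lem:Duality}, which is closely related to the local duality for the oriented distance of Bufetov and Dordzhiev \cite{BD}.

Extracting KPZ exponents from the curvature of the stationary current is the theme of Bal\'azs and Sepp\"al\"ainen \cite{BS}, and differences of currents are used to bound mixing times in \cite{FS,GNS}. The idea of trapping a process between two stationary processes of nearby densities is familiar from last passage percolation \cite{BBS,CP}. Finally, we use the matrix product form of the two-species stationary distribution \cite{DJLS,PEM} and its interpretation as a queue, due to Martin \cite{Mar}.

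\subsection{Outline of the paper}\label{sec:Outline}

In Section~\ref{sec:Lines}, we write $P_t$ as an average of kernels indexed by periodic arrangements of lines. Particles travel on the lines, and can only switch to a line which overtakes them. In Section~\ref{sec:Variational}, we show that for every arrangement, the height function obeys a variational formula up to a small error. Together with the curvature of the current, this forces the slopes of the lines to spread out. Section~\ref{sec:Coalescence} turns approximate information into exact statements about configurations. We show that processes with different numbers of particles become ordered, that second class particles sit near the maximum of the height function, and that a perturbation on top of a high hill is forgotten. These three facts give the upper bound in Theorem~\ref{thm:Uniform} in Section~\ref{sec:Upper}. Section~\ref{sec:Lower} contains the lower bound and the proof of Theorem~\ref{thm:Main}. Bounded $k$ is treated in the appendix.

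Throughout, $C$ denotes an absolute constant which may change from line to line.

\subsection{Open problems}\label{sec:Open}

Theorem~\ref{thm:Uniform} and the convergence in \cite{ACS} suggest that there is a limit profile.

\begin{question}
Let $k/N\to\rho\in(0,1/2]$. Does $d(\delta t_*)$ converge to the worst-case distance from equilibrium of the periodic KPZ fixed point, taken modulo vertical shifts, at the corresponding time?
\end{question}

We expect the order $t_*$ to persist when the right-hand side of \eqref{eq:Asym} is replaced by a positive constant, but our proof does not give this. The conjecture of Jara on general conservative systems \cite[Conjecture~1.4]{SS} is also not addressed here.

\section{The ASEP on the circle as a random arrangement of lines}\label{sec:Lines}

This section collects known facts in the form in which we need them.

\subsection{Height functions and the canonical coupling}\label{sec:Heights}

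We view configurations as $N$-periodic functions on $\Z$, and write $\eta\leq\sigma$ for the sitewise order. A \textbf{height function} with $j$ particles is a map $h\colon\Z\to\Z$ such that $\eta(x)=h(x-1)-h(x)$ defines an element of $\Omega_{N,j}$. We write $h^\eta$ for the height function of $\eta$ with $h^\eta(0)=0$. A jump from $x$ to $x+1$ raises $h$ by one on $x+N\Z$, and the opposite jump lowers it.

For any $f\colon\Z\to\R$ with $f(\cdot+N)=f(\cdot)-j$ for some $j\in\R$, the function $\tilde f(x):=f(x)+jx/N$ is periodic. We define the \textbf{oscillation}
\[
\osc(f):=\max\tilde f-\min\tilde f ,
\]
which is a seminorm, and put $\osc(\eta):=\osc(h^\eta)$. The latter is invariant under reflections of the circle, and is at most the number of particles of $\eta$. Hence, if $\eta\leq\sigma$ differ in at most $m$ sites, then
\begin{equation}\label{eq:OscOrdered}
\osc(h^\sigma-h^\eta)\leq m .
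\end{equation}

In the \textbf{canonical coupling}, each edge $\{x,x+1\}$ of $\Z_N$ has two Poisson clocks, of rates $1$ and $q$, which are shared by all processes. When they ring, $h(x)$ is replaced by
\[
\min\big(h(x-1),h(x+1)+1\big),\qquad\text{respectively}\qquad\max\big(h(x-1)-1,h(x+1)\big) .
\]
This coupling preserves the order of configurations. The two updates are also monotone in $h$ and commute with adding constants. So for two height functions with the same number of particles,
\begin{equation}\label{eq:MaxPrinciple}
t\mapsto\osc(h_t-h'_t)\quad\text{is non-increasing.}
\end{equation}
For an ordered pair $\zeta^-\leq\zeta^+$, the particles of $\zeta^-$ are \textbf{first class particles} and those of $\zeta^+-\zeta^-$ are \textbf{second class particles}.

\begin{lemma}\label{lem:Equilibrium}
Let $\eta\sim\mu_{N,j}$ and $h_0=h^\eta$. Then $\E[\osc(\eta)]\leq C\sqrt j$ and
\begin{equation}\label{eq:Current}
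\E[h_t(0)]=(1-q)\,t\,\frac{j(N-j)}{N(N-1)} .
\end{equation}
If $j(1-j/N)\to\infty$, then $u\mapsto\tilde h^\eta(\lfloor uN\rfloor)/\sqrt{j(1-j/N)}$ converges weakly, in the uniform norm, to a standard Brownian bridge on $[0,1]$.
\end{lemma}

\begin{proof}
The process $\tilde h^\eta(x)/(N-x)$ for $0\leq x<N$ is a martingale, and $\E[\tilde h^\eta(x)^2]\leq j$. Doob's inequality on $[0,N/2]$ and reflection give the first claim. The identity \eqref{eq:Current} follows from stationarity, as $\E[\eta(0)(1-\eta(1))]=j(N-j)/(N(N-1))$. The last claim is the invariance principle for sampling without replacement \cite[Section~24]{Bil}.
\end{proof}

\subsection{Construction of the ASEP using affine permutations}\label{sec:Hecke}

For $x\in\Z_N$, let $T_x$ be the Markov kernel on height functions which acts on the pattern $(\eta(x),\eta(x+1))$ as follows. The pattern $10$ becomes $01$. The pattern $01$ becomes $10$ with probability $q$. Nothing else changes. More generally, $T_x$ acts on tuples of height functions whose configurations $\eta^1\leq\dots\leq\eta^r$ are ordered, by using one coin for all coordinates. On such \textbf{ordered tuples}, the canonical coupling has generator $\sum_x(T_x-I)$. We also use $T_x$ for the induced kernels on configurations.

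These kernels satisfy the Hecke relations \cite{ADHR,Buf}
\begin{equation}\label{eq:Hecke}
T_x^2=(1-q)T_x+qI,\qquad T_xT_{x+1}T_x=T_{x+1}T_xT_{x+1},\qquad T_xT_y=T_yT_x\quad(y\neq x\pm1).
\end{equation}
They are usually stated for configurations. They hold for height functions as well, since each relation leaves the heights at some site untouched.

An \textbf{affine permutation} is a bijection $w\colon\Z\to\Z$ with $w(z+N)=w(z)+N$ and $\sum_{z\in[N]}(w(z)-z)=0$. These form a group, generated by the maps $\sr_x$ which exchange $x+iN$ and $x+1+iN$ for all $i\in\Z$. An \textbf{inversion} of $w$ is a pair $z<z'$ with $w(z)>w(z')$. A \textbf{reduced word} for $w$ is a shortest sequence $(x_1,\dots,x_n)$ with $w=\sr_{x_n}\circ\dots\circ\sr_{x_1}$, and $n$ is the length of $w$. We use three standard facts; see \cite[Sections 3.1, 3.3 and 8.3]{BB}.
\begin{itemize}
\item The length is the number of inversions, counted up to shifts by $(N,N)$.
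\item By the last two relations in \eqref{eq:Hecke}, the kernel $T_w:=T_{x_1}\cdots T_{x_n}$ does not depend on the choice of the reduced word.
\item If every inversion of $v$ is an inversion of $w$, then a reduced word for $v$ extends to one for $w$. In particular, $T_w=T_vT_{w'}$ for some $w'$.
\end{itemize}

Let $(w_t)_{t\geq0}$ be the Markov chain, started from the identity, which moves from $w$ to $\sr_x\circ w$ at rate $1$ if this increases the length, and at rate $q$ otherwise.

\begin{lemma}\label{lem:Mixture}
On ordered tuples, the canonical coupling has transition kernel $\E[T_{w_t}]$ at time $t$. In particular, $P_t=\E[T_{w_t}]$. Moreover, $w_t$ has the same law as $\hat w_t$, where $\hat w(z):=-w^{-1}(-z)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Hecke}, the product $T_w(T_x-I)$ equals $T_{\sr_x\circ w}-T_w$ if the length increases, and $q(T_{\sr_x\circ w}-T_w)$ otherwise. So $\frac{d}{dt}\E[T_{w_t}]=\E[T_{w_t}]\sum_x(T_x-I)$, which is the first claim. By the color-position symmetry \cite{BoBu,Buf}, stated for this chain in \cite[Section~2.3]{BP}, the permutations $w_t$ and $w_t^{-1}$ have the same law. Conjugation by $z\mapsto-z$ permutes the generators, so it preserves the law as well.
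\end{proof}

We picture a reduced word for $w$ as an arrangement of \textbf{lines}. Line $z$ starts at site $z$ and ends at site $w(z)$. In step $i$, the lines at $x_i$ and $x_i+1$ trade places, as do their shifts by multiples of $N$. We say that the line moving to the right \textbf{overtakes} the other one. Line $z$ overtakes line $z'$ exactly once if $(z,z')$ is an inversion, and never otherwise. Each line carries the particle or hole at its current site. Then $T_w$ is described by the following rule.
\begin{quote}
\emph{When a vacant line overtakes an occupied line, they exchange their contents with probability $1-q$. At all other crossings, both lines keep their contents.}
\end{quote}
The \textbf{displacement} of line $z$ is $w(z)-z$. We list the displacements of the lines $z\in[N]$ in decreasing order as
\[
D_1(w)\geq D_2(w)\geq\dots\geq D_N(w).
\]
When we count lines, particles or holes on the circle, we identify shifts by multiples of $N$.

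\section{A variational formula and the displacements of lines}\label{sec:Variational}

The goal of this section is Proposition~\ref{pro:Spread}. It states that at times of order $t_*$, the displacement $D_i(w_t)$ drops by more than $2N$ when $i$ increases by a large multiple of $\sqrt k$.

\subsection{The variational formula in the totally asymmetric case}\label{sec:Exact}

For $q=0$, the kernel $T_w$ is deterministic. We denote its output by $w*h$, and keep this notation for all $q$. Set
\[
\Gamma_w(x,y):=\big|\{z\in\Z\colon z\leq x\text{ and }w(z)>y\}\big| .
\]

\begin{lemma}\label{lem:Exact}
Let $w$ be an affine permutation and $h$ a height function with $j\in[N-1]$ particles.
\begin{enumerate}
\item[(i)] For all $y\in\Z$, we have $(w*h)(y)=\min_{x\in\Z}\big(h(x)+\Gamma_w(x,y)\big)$.
\item[(ii)] Every minimizer $x$ satisfies $y-D_j(w)-N<x<y-D_{j+1}(w)+N$.
\item[(iii)] If $(z,z')$ is an inversion and line $z'$ is occupied in $w*h$, then so is line $z$.
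\end{enumerate}
\end{lemma}

\begin{proof}
For the identity, $\Gamma_w(x,y)=\max(x-y,0)$ and (i) is clear. Suppose that $w'=\sr_y\circ w$ is longer than $w$, that is, $w^{-1}(y)<w^{-1}(y+1)$. Checking the three possible positions of $x$ relative to these two numbers gives
\[
\Gamma_{w'}(x,y)=\min\big(\Gamma_w(x,y-1),\Gamma_w(x,y+1)+1\big),
\]
while $\Gamma_{w'}(x,\cdot)=\Gamma_w(x,\cdot)$ outside $y+N\Z$. This is the update which turns $w*h$ into $w'*h$, and it commutes with minima. So (i) follows by induction.

For (ii), compare $x$ with $x+N$. We find that at least $j$ of the lines $z\in(x,x+N]$ have $w(z)>y$, whence $D_j>y-x-N$. Comparing with $x-N$, at most $j$ of the lines $z\in(x-N,x]$ have $w(z)>y$, whence $D_{j+1}<y-x+N$.

We prove (iii) by induction along a reduced word. Write $z\succ z'$ if line $z$ has overtaken line $z'$ so far. This relation is transitive, and it never relates a line to one of its shifts. Consider the step in which $z$ overtakes $z'$. If no exchange occurs, the property is preserved, since $q=0$. Otherwise, $z$ becomes occupied and $z'$ becomes vacant. Up to shifts, a violation must then come from a vacant line $y\succ z$ or from an occupied line $y\prec z'$. In the first case, $y\succ z'$ held before the step, so $y$ was occupied. It is still occupied, as it is not a shift of $z'$. In the second case, $z\succ y$ held before the step, so $y$ was vacant. It is still vacant, as it is not a shift of $z$.
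\end{proof}

\subsection{An approximate variational formula for general asymmetry}\label{sec:Approx}

The next result holds for every $w$, however long it is.

\begin{proposition}\label{pro:Approx}
Let $h$ have $j$ particles, and let $h'\sim T_w(h,\cdot)$. Then $h'\leq w*h$, and for all integers $r\geq0$,
\[
\P\big(\max(w*h-h')>r\big)\leq jq^{r+1} .
\]
\end{proposition}

The proof uses a duality. Let $\check T_x$ be the mirror image of $T_x$. It turns the pattern $01$ at $(x,x+1)$ into $10$, and it turns $10$ into $01$ with probability $q$. For height functions $h,g$ with the same number of particles, the difference $u=h-g$ is periodic, and we set
\[
W(h,g):=\one_{\{\min u\geq0\}}\prod_{x\in\Z_N\colon u(x)=u(x-1)+1}\big(1-q^{u(x)}\big)\in[0,1].
\]

\begin{lemma}\label{lem:Duality}
For all $x\in\Z_N$, we have $\sum_{h'}T_x(h,h')W(h',g)=\sum_{g'}\check T_x(g,g')W(h,g')$.
\end{lemma}

\begin{proof}
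We distinguish the patterns of $h$ and $g$ at $(x,x+1)$. Suppose that one of them is $00$ or $11$. Then that function does not move. A move of the other one shifts a single nonzero increment of $u$ past a zero increment, which does not change $W$.

In the remaining cases, $u(x-1)=u(x+1)=:a$. If the patterns are $10$ for $h$ and $01$ for $g$, then both kernels raise $u(x)$ by one. If they are $01$ and $10$, then both lower $u(x)$ by one with probability $q$.

Finally, suppose that the patterns agree, so that $u(x)=a$. We may assume $\min u\geq0$, as otherwise both sides vanish. One of the two kernels raises $u(x)$, which multiplies $W$ by $1-q^{a+1}$. The other one lowers $u(x)$ with probability $q$. Lowering multiplies $W$ by $1-q^a$, read as $0$ when $a=0$. We conclude since $(1-q)+q(1-q^a)=1-q^{a+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:Approx}]
Every outcome of $T_x(h,\cdot)$ is at most $\sr_x*h$, and $h\mapsto\sr_x*h$ is monotone. Hence $h'\leq w*h$.

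Let $(x_1,\dots,x_n)$ be a reduced word for $w$. Apply $\check T_{x_n},\dots,\check T_{x_1}$, in this order, to $g:=w*h$. This runs through the arrangement backwards, and we claim that every line keeps its content. Indeed, when $\check T_{x_i}$ is applied, the line at $x_i+1$ is the one which overtook the line at $x_i$. By Lemma~\ref{lem:Exact}(iii) and induction, the pattern is not $10$, so the contents of the two sites are swapped along with the lines. Thus the result is a deterministic height function $g_0$ which does not depend on $q$. Iterating Lemma~\ref{lem:Duality} gives
\[
\E\big[W(h',g-r)\big]=W(h,g_0-r).
\]
For $q=0$ and $r=0$, the left-hand side equals $1$, so $h\geq g_0$. The product defining $W$ has at most $j$ factors. For general $q$, we therefore get
\[
\P(h'\geq g-r)\geq W(h,g_0-r)\geq(1-q^{r+1})^j\geq1-jq^{r+1}.\qedhere
\]
\end{proof}

From now until the end of the proof of Theorem~\ref{thm:Uniform}, we assume that $k$ is large and that \eqref{eq:Asym} holds. We set
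\[
R:=\lceil\sqrt k\,\rceil,\qquad\text{so that}\qquad q^R\leq e^{-(1-q)\sqrt k}\leq k^{-2}.
\]
All configurations will have fewer than $2k$ particles. Since $(1-q)^{-1}\leq\sqrt k$, Proposition~\ref{pro:Approx} then gives
\begin{equation}\label{eq:Approx}
\P\big(\max(w*h-h')>R\big)\leq\frac2k\qquad\text{and}\qquad\E\big[\max(w*h-h')\big]\leq R+1 .
\end{equation}

\subsection{Estimates on the displacements}\label{sec:Spread}

The stationary current \eqref{eq:Current} is strictly concave in $j$. We now show that lines with similar displacements cannot produce this concavity.

\begin{proposition}\label{pro:Spread}
Let $1\leq i<i'\leq2k$ with $i'-i\geq3R$. Then for all $t>0$,
\[
\P\big(D_i(w_t)-D_{i'}(w_t)\leq2N\big)\leq\frac{26N^2}{(1-q)(i'-i)t}+\frac{12}{k}.
\]
\end{proposition}

\begin{proof}
Let $m:=\lfloor(i'-i-1)/2\rfloor$ and $j:=i+m$. Then $m\geq\max(R,(i'-i)/4)$ and $j+m+1\leq i'$. Consider an ordered triple $(h^1,h^2,h^3)$ with $j-m$, $j$ and $j+m$ particles, and set
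\[
X:=2h^2-h^1-h^3,\qquad U:=h^2-h^1 .
\]
The function $X$ is periodic, with $m$ unit steps up and $m$ unit steps down per period. So $\max X-\min X\leq m$. The function $U$ is non-increasing, and $U(x+N)=U(x)-m$.

We begin with two deterministic bounds. For an affine permutation $w$, let
\[
X^w:=2(w*h^2)(0)-(w*h^1)(0)-(w*h^3)(0),
\]
and let $x_1,x_2,x_3$ be minimizers in Lemma~\ref{lem:Exact}(i) for $h^1,h^2,h^3$ at $y=0$. Using $x_2$ as a candidate for $h^1$ and $h^3$, we get
\[
X^w\geq X(x_2)\geq X(0)-m .
\]
Using $x_1$ and $x_3$ as candidates for $h^2$, we get $X^w\leq X(x_3)+U(x_1)-U(x_3)$. If $D_i(w)-D_{i'}(w)\leq2N$, then $x_3<x_1+4N$ by Lemma~\ref{lem:Exact}(ii), and so
\[
X^w\leq X(0)+5m .
\]
Now run the triple in the canonical coupling, and let $Y_s:=X_s(0)-X_0(0)$. Lemma~\ref{lem:Mixture} and \eqref{eq:Approx} show that for every initial triple and every $s\geq0$,
\begin{align}
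\P(Y_s<-3m)&\leq6/k,\label{eq:YLow}\\
\P\big(D_i(w_s)-D_{i'}(w_s)\leq2N\big)&\leq\P(Y_s\leq7m)+6/k.\label{eq:YUp}
\end{align}
The left-hand side of \eqref{eq:YUp} does not depend on the triple. So it suffices to find one triple for which $Y_t$ is likely to be large.

Let $\kappa$ be the supremum of $\E[Y_s]$ over all $s\leq t$ and all initial triples. It is finite, as $Y$ jumps at rate at most $2$ and by at most $2$. In a uniformly chosen ordered triple, each configuration is uniform. Hence \eqref{eq:Current} gives
\[
\kappa\geq2(1-q)tm^2N^{-2}.
\]
Let $\tau:=\inf\{s\geq0\colon Y_s\geq11m\}$. The law of $Y$ depends only on the three initial configurations, so some triple maximizes $\P(\tau\leq t)$. Call the maximum $p$. By the strong Markov property, every triple and every $s\leq t$ satisfy
\[
\E[Y_s]=\E[Y_{s\wedge\tau}]+\E\big[(Y_s-Y_\tau)\one_{\{\tau\leq s\}}\big]\leq13m+p\kappa .
\]
Thus $1-p\leq13m/\kappa$. For the maximizing triple, we apply \eqref{eq:YLow} after time $\tau$ and obtain $\P(Y_t<8m)\leq13m/\kappa+6/k$. Inserting this into \eqref{eq:YUp} proves the claim.
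\end{proof}

\section{Ordering and coalescence of configurations}\label{sec:Coalescence}

An approximation of height functions does not control the total variation distance. In this section, we prove three statements which concern the configurations site by site.

\subsection{Ordering of configurations with different numbers of particles}\label{sec:Ordering}

For any initial configuration, the particles end up on the fastest lines, except within a window of displacements.

\begin{lemma}\label{lem:Sorting}
Let $w$ be an affine permutation, let $R<j\leq2k-R$, and apply $T_w$ to some $\eta\in\Omega_{N,j}$. With probability at least $1-4/k$,
\begin{enumerate}
\item[(i)] every line with displacement at most $D_{j+R}-N$ ends vacant, and
\item[(ii)] every line with displacement at least $D_{j-R}+N$ ends occupied.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a reduced word in which the lines are straight. Place line $z$ at position $z+\epsilon_z+\theta(w(z)-z)$ at time $\theta\in[0,1]$, where the offsets $\epsilon_z\in(0,1)$ are $N$-periodic. For generic offsets, two crossings are simultaneous only if they are shifts of each other. Two lines cross, once, exactly when they form an inversion. So the crossings in chronological order form a reduced word for $w$.

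Label all particles and holes, and let them stay on their lines except at exchanges. They follow continuous paths. At an exchange, the particle moves to the faster line and the hole moves to the slower line. Hence the speed of a particle never decreases, and the speed of a hole never increases.

For (i), call a line \emph{fast} if its displacement is at least $D_{j+R}$. There are at least $j+R$ fast lines, so at least $R$ holes end on fast lines. These holes are on fast lines at all times. Suppose that a given particle ends on a line with displacement at most $D_{j+R}-N$. Then its speed never exceeds this value. Each of the $R$ holes gains a distance of at least $N$ on it, and so passes it on the circle. Consequently, the particle is overtaken at least $R$ times by a vacant fast line, and never switches to such a line. At each crossing of this type, it switches with probability $1-q$, given the past. So this event has probability at most $q^R$. A union bound over the particles shows that (i) fails with probability at most $jq^R\leq2/k$.

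For (ii), call a line \emph{slow} if its displacement is at most $D_{j-R}$. Fewer than $j-R$ lines are not slow, so at least $R$ particles are on slow lines at all times. A hole which violates (ii) passes each of them, and never switches to a slow line. For a given hole, this has probability at most $q^R$. Such a hole must start on a line which is not slow, so there are at most $j$ candidates.
\end{proof}

For an affine permutation $w$, let $\alpha(w)\in\Omega_{N,k}$ be the indicator of those $k$ sites $z\in[N]$ for which $w(z)$ is largest.

\begin{proposition}\label{pro:Ordering}
Let $\delta\in(0,1]$ and let $M\geq6$ be an integer. Set $t=\delta t_*$ and $m=MR$, and assume $m\leq k/4$. Then each of the following statements holds with probability at least $1-C/(M\delta)$.
\begin{enumerate}
\item[(a)] We have $\eta_t\leq\sigma_t$. Here $\eta\in\Omega_{N,j}$ and $\sigma\in\Omega_{N,j+m}$ are fixed, $|j-k|\leq m$, and $\eta_t,\sigma_t$ are coupled in any way such that their laws given $w_t$ are $T_{w_t}(\eta,\cdot)$ and $T_{w_t}(\sigma,\cdot)$.
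\item[(b)] The ASEP started from any fixed $\sigma\in\Omega_{N,k+m}$ satisfies $\osc(\sigma_t)\leq2m$.
\item[(c)] We have $\osc(\alpha(w_t))\leq4m$.
\end{enumerate}
\end{proposition}

\begin{proof}
The quantities $N^2/((1-q)mt)$, $\sqrt k/m$ and $1/k$ are all at most $1/(M\delta)$. Each event which we discard below has probability at most $C/(M\delta)$.

For (a), Proposition~\ref{pro:Spread} lets us assume $D_{j+R}-D_{j+m-R}>2N$. Then every displacement is at most $D_{j+R}-N$ or at least $D_{j+m-R}+N$. By Lemma~\ref{lem:Sorting}, the lines of the first kind end vacant in $\eta_t$, and those of the second kind end occupied in $\sigma_t$.

For (b), we use (a) to dominate $\sigma_t$ by a uniform configuration with $k+2m$ particles. By Lemma~\ref{lem:Equilibrium} and Markov's inequality, we may assume that the latter has oscillation at most $m$. Now apply \eqref{eq:OscOrdered}.

For (c), consider the lines with displacement at least $D_k+N$. Let $\phi^{\mathrm{in}}(w)$ and $\phi^{\mathrm{out}}(w)$ be the indicators of their starting sites and of their final sites. By Proposition~\ref{pro:Spread}, we may assume that $w_t$ has at least $k-m$ such lines. Apply $T_{w_t}$ to an independent uniform configuration with $k+R$ particles. The result is uniform, so we may assume that it has oscillation at most $m$. By Lemma~\ref{lem:Sorting}(ii), we may also assume that it dominates $\phi^{\mathrm{out}}(w_t)$. Thus, by \eqref{eq:OscOrdered}, the configuration $\phi^{\mathrm{out}}(w_t)$ has at least $k-m$ particles and oscillation at most $3m$, with probability at least $1-C/(M\delta)$.

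The map $w\mapsto\hat w$ turns a line from $z$ to $y$ into a line from $-y$ to $-z$, which has the same displacement. So $\phi^{\mathrm{in}}(\hat w)$ is the mirror image of $\phi^{\mathrm{out}}(w)$. By Lemma~\ref{lem:Mixture}, the previous conclusion also holds for $\phi^{\mathrm{in}}(w_t)$. Finally, a line $z\in[N]$ with displacement at least $D_k+N$ ends to the right of all lines $z'\in[N]$ with displacement at most $D_k$, and there are more than $N-k$ of those. Hence $\phi^{\mathrm{in}}(w_t)\leq\alpha(w_t)$, and \eqref{eq:OscOrdered} gives (c).
\end{proof}

\subsection{The location of second class particles in equilibrium}\label{sec:Queue}

Let $R\leq m\leq k/2$. We recall the stationary distribution $\pi$ of the canonical coupling on pairs $\zeta^-\leq\zeta^+$ with $k-m$ and $k+m$ particles. Define matrices indexed by $\{0,1,2,\dots\}$, whose only nonzero entries are
\[
\mathsf D_{i,i}=\mathsf E_{i,i}=\mathsf E_{i+1,i}=1,\qquad\mathsf D_{i,i+1}=1-q^{i+1},\qquad\mathsf A_{i,i}=q^i,
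\]
with $0^0=1$. They satisfy
\[
\mathsf{DE}-q\mathsf{ED}=(1-q)(\mathsf D+\mathsf E),\qquad\mathsf{DA}-q\mathsf{AD}=\mathsf{AE}-q\mathsf{EA}=(1-q)\mathsf A .
\]
By \cite{DJLS,PEM}, these relations imply that $\pi(\zeta^-,\zeta^+)$ is proportional to the trace of $\mathsf X_1\cdots\mathsf X_N$. Here $\mathsf X_x$ is $\mathsf D$, $\mathsf A$ or $\mathsf E$ when $x$ carries a first class particle, a second class particle or a hole, respectively. The proof of the next lemma uses Martin's reading of this trace as a queue \cite{Mar}.

\begin{lemma}\label{lem:Queue}
We can realize $(\zeta^-,\zeta^+)\sim\pi$ together with some $\beta\sim\mu_{N,k-m}$, independent of $\zeta^+$, such that with probability at least $1-3/k$, every site $x$ with a second class particle satisfies
\begin{equation}\label{eq:NearMax}
\tilde h^{\zeta^-}(x)\geq\max\tilde h^{\zeta^-}-\osc(\beta)-R .
\end{equation}
\end{lemma}

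\begin{proof}
Expand the trace as a sum over sequences $(Q_x)_{x\in\Z_N}$ of non-negative integers, with weights $\prod_x(\mathsf X_x)_{Q_{x-1},Q_x}$. After normalization, this defines a joint law of $(\zeta^-,\zeta^+,Q)$. Set
\[
\beta(x):=\zeta^-(x)+Q_{x-1}-Q_x\in\{0,1\}.
\]
Then $\beta\in\Omega_{N,k-m}$, and $Q$ agrees with $h^\beta-h^{\zeta^-}$ up to a constant. Since $Q\geq0$, the bound \eqref{eq:NearMax} holds whenever $Q_x\leq R$.

Fix $\beta$ and $\zeta^+$, and read the sites from $N$ down to $1$. The factors in the weight are then transition probabilities from $Q_x$ to $Q_{x-1}$. Call $x$ a \emph{service} if $\zeta^+(x)=1$ and $\beta(x)=0$. If $x$ is not a service, then $Q_{x-1}=Q_x+\beta(x)-\zeta^+(x)$. At a service, $Q_{x-1}=Q_x-1$ with probability $1-q^{Q_x}$. With the remaining probability, $Q_{x-1}=Q_x$ and the service is \emph{unused}. The second class particles are exactly the unused services.

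To realize this chain, give the services independent variables $G_x$ with $\P(G_x\geq i)=q^i$ for integers $i\geq0$. Declare $x$ unused if $Q_x\leq G_x$. Let $\Phi$ be the resulting random map $Q_N\mapsto Q_0$, and let $n_\Phi$ be its number of fixed points. The total weight of the pair $(\beta,\zeta^+)$ is $Z=\E[n_\Phi]$. Observe that $\Phi(i)-i$ is the number of unused services minus $2m$. It is non-negative at $i=0$, has increments in $\{0,-1\}$, and equals $-2m$ once $i>N+\max_xG_x$. So the fixed points form a non-empty interval, and $1\leq Z<\infty$.

Condition on a trajectory which starts and ends at $i$. Then $i+1$ is a fixed point as well if and only if $G_x\geq Q_x+1$ at all $2m$ unused services. This has conditional probability $q^{2m}$. Summing over $i$ gives $\E[n_\Phi-1]=q^{2m}Z$, and hence $Z=(1-q^{2m})^{-1}$. Since $Z$ does not depend on $(\beta,\zeta^+)$, these two configurations are independent and uniform. The closed trajectories with $Q_x>R$ at some unused service have total weight at most
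\[
\P\big(\max_xG_x>R\big)+\E[n_\Phi-1]\leq2kq^R+q^{2m}Z\leq3Z/k .\qedhere
\]
\end{proof}

\subsection{A sufficient condition for coalescence}\label{sec:Forget}

The variational formula suggests that the initial condition only matters where its height function is low. The next lemma is an exact version of this.

\begin{lemma}\label{lem:Forget}
Let $w$ be an affine permutation, let $\alpha=\alpha(w)$, and let $1\leq n_1<n_2<n_3\leq N$. Suppose that $\eta,\eta'\in\Omega_{N,k}$ agree on $[N]\setminus(n_1,n_2]$. Suppose also that for both $\xi\in\{\eta,\eta'\}$, the function $S(x):=\sum_{z=1}^x(\alpha(z)-\xi(z))$ satisfies
\begin{equation}\label{eq:Hill}
S\geq R\ \text{ on }[n_1,n_3]\qquad\text{and}\qquad S\geq S(n_3)+R\ \text{ on }[n_1,n_2].
\end{equation}
Then $\TV{T_w(\eta,\cdot)-T_w(\eta',\cdot)}\leq4/k$.
\end{lemma}

\begin{proof}
Call a line $z\in[n_3]$ \emph{fast} if $\alpha(z)=1$, and \emph{slow} otherwise. Let $v$ be the permutation of $[n_3]$ which moves the slow lines to the left of the fast lines, keeping the order within each group. Extend $v$ to an affine permutation which fixes the rest of $[N]$. Up to shifts, its inversions are the pairs $z<z'$ with $z$ fast and $z'$ slow. By the definition of $\alpha$, these are inversions of $w$. Hence $T_w=T_vT_{w'}$, and it suffices to treat $T_v$. Under $T_v$, particles only pass from slow lines to fast lines.

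We group the lines into the blocks $I_1=[1,n_1]$, $I_2=(n_1,n_2]$ and $I_3=(n_2,n_3]$ according to their starting sites. Let $\mathcal A$ be the event that all slow lines of $I_2\cup I_3$ end vacant, and all fast lines of $I_2$ end occupied. We claim that
\begin{equation}\label{eq:EventA}
T_v(\xi,\mathcal A)\geq1-2/k\qquad\text{for }\xi\in\{\eta,\eta'\}.
\end{equation}
Both parts of $\mathcal A$ depend only on the final configuration, so we may use a different reduced word for each of them.

First, move the slow lines to their final positions one at a time, starting with the leftmost one. Before the turn of line $x\in I_2\cup I_3$, the lines in $[1,x-1]$ have only met each other. So at least $S(x-1)\geq R$ of them are fast and vacant, and each of these overtakes line $x$. Thus line $x$ ends occupied with probability at most $\xi(x)q^R$.

Second, move the fast lines one at a time, starting with the rightmost one. Before the turn of line $x\in I_2$, the lines in $(x,n_3]$ have only met each other. So at least $\sum_{x<z\leq n_3}(\xi(z)-\alpha(z))=S(x)-S(n_3)\geq R$ of them are slow and occupied. Thus line $x$ ends vacant with probability at most $q^R$. There are $k$ particles and at most $k$ fast lines, so \eqref{eq:EventA} follows.

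We now couple the two processes along a third reduced word, which has three stages.
\begin{enumerate}
\item Perform the crossings within $I_1$ and within $I_3$, with the same coins in both processes. Afterwards, the lines of $I_1\cup I_3$ have the same contents in both. The slow lines of $I_1$ and the fast lines of $I_3$ have no further crossings.
\item Move the fast lines of $I_2$ past the slow lines of $I_2\cup I_3$ to their right, with any coupling of the coins. The fast lines of $I_2$ have no further crossings.
\item Move the slow lines of $I_2\cup I_3$, one after another, past the fast lines of $I_1$. Those which are vacant at the start of this stage have no effect. For each $i$, use the same coins in both processes for the $i$-th occupied one.
\end{enumerate}
Suppose that both processes end in $\mathcal A$. Then their final configurations agree on all lines, except possibly the fast lines of $I_1$. By conservation of particles, the number of occupied slow lines of $I_2\cup I_3$ at the start of stage (3) is the same in both processes. So the fast lines of $I_1$ undergo the same sequence of updates, and they agree as well. We conclude by \eqref{eq:EventA}.
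\end{proof}

\section{The upper bound in Theorem~\ref{thm:Uniform}}\label{sec:Upper}

\subsection{Strategy for the proof}\label{sec:Strategy}

Fix $\delta\in(0,1]$. Choose an integer $M$ with $6\leq M\leq C/\delta$ such that the failure probabilities in Proposition~\ref{pro:Ordering} are at most $1/10$. In this section,
\[
t:=\delta t_*,\qquad m:=MR,\qquad\mu:=\mu_{N,k+m},
\]
and $k$ is sufficiently large depending on $\delta$.

We couple two processes over three time intervals of length $t$. In the first interval, both get trapped between the components of a stationary pair $\zeta^-\leq\zeta^+$. From then on, they can only differ at the second class particles of this pair. In the second interval, the height function of $\zeta^+$ forms a high hill with a probability which is small, but bounded away from zero. By Lemma~\ref{lem:Queue}, the second class particles then sit near its top. In the third interval, Lemma~\ref{lem:Forget} removes all disagreements at once.

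\subsection{Creating a hill in the height function}\label{sec:Hill}

Let $\psi(u):=\dist(u,\Z)$. For a constant $K$, chosen in Lemma~\ref{lem:Tubes}, define $\Psi(x):=Km\,\psi(x/N)$ and
\[
\cU_r:=\big\{\sigma\in\Omega_{N,k+m}\colon\osc(h^\sigma-\Psi)\leq rm\big\}.
\]
Call $\sigma\in\Omega_{N,k+m}$ \textbf{flat} if $\osc(\sigma)\leq2m$. A hill is much less likely than a failure of the first step, so a union bound cannot combine the two. We use time reversal instead.

\begin{lemma}\label{lem:Reach}
Every flat $\sigma$ satisfies $P_t(\sigma,\cU_5)\geq\mu(\cU_1)/2$.
\end{lemma}

\begin{proof}
The transpose of $P_t$ is the transition kernel of the mirror image of the ASEP, and flatness is invariant under reflection. So Proposition~\ref{pro:Ordering}(b) gives $\sum_{\sigma'\text{ flat}}P_t(\sigma',\sigma'')\geq1/2$ for every $\sigma''$. Since $\mu$ is uniform, summing over $\sigma''\in\cU_1$ yields
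\[
\sum_{\sigma'\text{ flat}}\mu(\sigma')P_t(\sigma',\cU_1)\geq\mu(\cU_1)/2 .
\]
Hence $P_t(\sigma',\cU_1)\geq\mu(\cU_1)/2$ for some flat $\sigma'$. Any flat $\sigma$ has $\osc(h^\sigma-h^{\sigma'})\leq4m$. By \eqref{eq:MaxPrinciple}, in the canonical coupling, $\sigma'_t\in\cU_1$ implies $\sigma_t\in\cU_5$.
\end{proof}

\begin{lemma}\label{lem:Tubes}
There is an absolute constant $K\geq400$ such that, for all $k$ sufficiently large depending on $M$, and all $N\geq2k$,
\[
\mu(\cU_1)\geq\exp(-CM^2)\qquad\text{and}\qquad\mu(\cU_5)\,\mu_{N,k-m}\big(\osc>Km/16\big)\leq\mu(\cU_1)/8 .
\]
\end{lemma}

\begin{proof}
It suffices to consider sequences with $k\to\infty$ and $k/N\to\rho\in[0,1/2]$. By Lemma~\ref{lem:Equilibrium}, under both $\mu_{N,k+m}$ and $\mu_{N,k-m}$, the function $u\mapsto\tilde h(\lfloor uN\rfloor)/m$ converges to $\lambda B$. Here $B$ is a standard Brownian bridge and $\lambda=\sqrt{1-\rho}/M\in[1/(2M),1]$. For functions on $[0,1]$, let $\osc$ denote the maximum minus the minimum. The Cameron--Martin formula gives
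\[
p_r:=\P\big(\osc(\lambda B-K\psi)\leq r\big)=\E\Big[\exp\Big(-\frac{2KB(1/2)}{\lambda}-\frac{K^2}{2\lambda^2}\Big)\one_{\{\osc(\lambda B)\leq r\}}\Big].
\]
The law of $\osc(B)$ has no atoms, so $\mu(\cU_r)\to p_r$. On the event in the last expectation, $|B(1/2)|\leq r/\lambda$. With $c_0:=\P(\osc(B)\leq1)>0$, we get
\[
p_1\geq c_0\exp\Big(-\frac{K^2/2+2K}{\lambda^2}\Big)\qquad\text{and}\qquad p_5\leq\exp\Big(-\frac{K^2/2-10K}{\lambda^2}\Big).
\]
Since $\P(\max|B|\geq a)\leq2e^{-2a^2}$, it follows that
\[
\frac{p_5}{p_1}\,\P\big(\osc(\lambda B)\geq K/16\big)\leq\frac2{c_0}\exp\Big(\frac{12K-K^2/512}{\lambda^2}\Big).
\]
As $\lambda\leq1$, this is at most $1/16$ when $K$ is a sufficiently large absolute constant. Both claims follow.
\end{proof}

\subsection{Coupling of the two processes}\label{sec:Coupling}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:Uniform}]
Let $\eta,\eta'\in\Omega_{N,k}$, and let $(\zeta^-_0,\zeta^+_0)\sim\pi$ be independent of $w_t$. Apply $T_{w_t}$ to $\eta$, to $\eta'$, and to the ordered pair $(\zeta^-_0,\zeta^+_0)$, independently given $w_t$. Then run all four configurations in the canonical coupling for a further time $t$. By Lemma~\ref{lem:Mixture}, the configurations $\eta_{2t}$ and $\eta'_{2t}$ have laws $P_{2t}(\eta,\cdot)$ and $P_{2t}(\eta',\cdot)$, and $(\zeta^-_{2t},\zeta^+_{2t})\sim\pi$.

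We use part (a) of Proposition~\ref{pro:Ordering} four times and part (b) once. With probability at least $1/2$, both $\eta_t$ and $\eta'_t$ lie between $\zeta^-_t$ and $\zeta^+_t$, and $\zeta^+_t$ is flat. The canonical coupling preserves the order. So by Lemma~\ref{lem:Reach}, the event
\[
\mathcal B:=\big\{\zeta^-_{2t}\leq\eta_{2t}\leq\zeta^+_{2t},\ \ \zeta^-_{2t}\leq\eta'_{2t}\leq\zeta^+_{2t},\ \ \zeta^+_{2t}\in\cU_5\big\}
\]
has probability at least $\mu(\cU_1)/4$. Enlarge the probability space by the configuration $\beta$ from Lemma~\ref{lem:Queue} for the pair $(\zeta^-_{2t},\zeta^+_{2t})$. Let $\mathcal G$ be the event that $\mathcal B$ occurs, that $\osc(\beta)\leq Km/16$, and that \eqref{eq:NearMax} holds for all second class particles. As $\beta$ is independent of $\zeta^+_{2t}$, Lemma~\ref{lem:Tubes} gives, for large $k$,
\begin{equation}\label{eq:ProbG}
\P(\mathcal G)\geq\frac{\mu(\cU_1)}4-\mu(\cU_5)\,\mu_{N,k-m}\big(\osc>Km/16\big)-\frac3k\geq\frac{\mu(\cU_1)}9 .
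\end{equation}

Set $n_1=\lfloor3N/8\rfloor$, $n_2=\lfloor5N/8\rfloor$ and $n_3=\lfloor3N/4\rfloor$. We claim that on $\mathcal G$, Lemma~\ref{lem:Forget} applies to $\eta_{2t}$ and $\eta'_{2t}$ for every $w$ with $\osc(\alpha(w))\leq4m$. We use $K\geq400$, $N\geq32$ and $R\leq m$.

By \eqref{eq:OscOrdered}, we have $\osc(h^{\zeta^-_{2t}}-\Psi)\leq7m$. So \eqref{eq:NearMax} shows that every $x\in[N]$ with a second class particle satisfies
\[
\Psi(x)\geq\max\Psi-7m-\frac{Km}{16}-R\geq Km\Big(\frac12-\frac1{2N}-\frac1{16}-\frac8K\Big)>\frac38Km .
\]
Hence $x\in(n_1,n_2]$, and $\eta_{2t}$ and $\eta'_{2t}$ agree outside this interval. Next, let $\xi\in\{\eta_{2t},\eta'_{2t}\}$. The function in Lemma~\ref{lem:Forget} is $S=h^\xi-h^{\alpha(w)}$, and $\osc(h^\xi-\Psi)\leq6m$ by \eqref{eq:OscOrdered}. As $S-\Psi$ is periodic and vanishes at $0$, we get $|S-\Psi|\leq10m$. Moreover,
\[
\Psi\geq\frac{Km}4\geq100m\ \text{ on }[n_1,n_3],\qquad\Psi-\Psi(n_3)\geq Km\Big(\frac18-\frac2N\Big)\geq25m\ \text{ on }[n_1,n_2].
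\]
This gives \eqref{eq:Hill}, and proves the claim.

Now we use $P_t=\E[T_{w_t}]$ once more, with an independent copy of $w_t$. By Proposition~\ref{pro:Ordering}(c) and Lemma~\ref{lem:Forget}, on the event $\mathcal G$,
\[
\TV{P_t(\eta_{2t},\cdot)-P_t(\eta'_{2t},\cdot)}\leq\frac1{10}+\frac4k\leq\frac12 .
\]
Together with \eqref{eq:ProbG}, Lemma~\ref{lem:Tubes} and $M\leq C/\delta$, this yields
\[
\bar d(3\delta t_*)\leq1-\mu(\cU_1)/18\leq1-\exp(-C\delta^{-2}).
\]
It remains to replace $\delta$ by $\delta/3$.
\end{proof}

\section{The lower bound in Theorem~\ref{thm:Uniform} and the proof of Theorem~\ref{thm:Main}}\label{sec:Lower}

\subsection{The lower bound on the distance from equilibrium}\label{sec:LowerBound}

We show that a hill of height of order $\sqrt{k/\delta}$ survives until time $\delta t_*$. We do not need to know where it moves, so first moments suffice.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:Uniform}]
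Let $t=\delta t_*$ and $m=\lceil\sqrt{k/\delta}\,\rceil$, with $k$ so large that $m\leq k/2$. Choose a pair $\zeta^-\leq\zeta^+$ with $k-m$ and $k+m$ particles uniformly at random, and let $\zeta\sim\mu_{N,k}$. Let $h^-,h^+,h$ be their height functions, vanishing at $0$. Define
\[
a:=\frac{h^-+h^+}2,\qquad\ell:=\frac{h^--h^+}2,\qquad f:=a+\varphi(\ell),\qquad\text{where }\varphi(u):=\dist(u,m\Z).
\]
At a second class particle, $a$ decreases by $1/2$ and $\ell$ increases by $1/2$, so $\varphi(\ell)$ changes by $\pm1/2$. Elsewhere, $\ell$ does not change. Since $\ell(x+N)=\ell(x)+m$, we see that $f$ is a height function with $k$ particles. It will be our random initial condition.

Let $w=w_t$ be independent of these choices, and set
\[
H^\pm:=w*h^\pm,\quad H:=w*h,\quad F:=w*f,\quad A:=\frac{H^-+H^+}2,\quad L:=\frac{H^--H^+}2 .
\]
Let $\gamma_0:=\max|h-a|$ and $\gamma:=\gamma_0+\max|H-A|$. We claim that
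\begin{equation}\label{eq:Transport}
0\leq F-A-\varphi(L)\leq2\gamma .
\end{equation}
Fix $y$. By Lemma~\ref{lem:Exact}(i) for $h^-=a+\ell$ and $h^+=a-\ell$, all $x\in\Z$ satisfy
\begin{equation}\label{eq:Cone}
a(x)+\Gamma_w(x,y)\geq A(y)+|\ell(x)-L(y)| .
\end{equation}
As $\varphi$ is $1$-Lipschitz, adding $\varphi(\ell(x))$ and minimizing over $x$ gives the first inequality in \eqref{eq:Transport}. For the second one, let $x$ be a minimizer for $H(y)$. Then $a(x)+\Gamma_w(x,y)\leq H(y)+\gamma_0\leq A(y)+\gamma$, so $|\ell(x)-L(y)|\leq\gamma$ by \eqref{eq:Cone}. Using $x$ as a candidate for $F(y)$ proves \eqref{eq:Transport}.

Next, we bound $\gamma$. Let $h^\pm_t,h_t,f_t$ be obtained by applying $T_w$ to $h^\pm,h,f$. The configurations of $h^\pm_t$ and $h_t$ are uniform. By Lemma~\ref{lem:Equilibrium} and \eqref{eq:Approx}, each of $\gamma_0$, $\osc(H)$ and $\osc(A)$ has expectation at most $C\sqrt k$. By \eqref{eq:Current}, \eqref{eq:Approx} and $H^\pm\geq h^\pm_t$,
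\[
\E[H(0)-A(0)]\leq\frac{(1-q)tm^2}{N(N-1)}+R+1\leq C\sqrt k .
\]
Also, \eqref{eq:Cone} gives $H\geq A-\gamma_0$. Hence
\[
\max|H-A|\leq H(0)-A(0)+2\gamma_0+\osc(H)+\osc(A),
\]
and we conclude that $\E[\gamma]\leq C\sqrt k$.

The function $L$ has increments in $\{0,\pm1/2\}$ and satisfies $L(y+N)=L(y)+m$. It therefore takes every value in $\frac12\Z$, and $\osc(\varphi(L))=m/2$. By \eqref{eq:Transport},
\[
\osc(f_t)\geq\frac m2-\Big(2\gamma+\osc(A)+\max(F-f_t)\Big).
\]
The bracket has expectation at most $C\sqrt k$. Markov's inequality gives $\P(\osc(f_t)\geq m/4)\geq1-C\sqrt\delta$, while $\mu_{N,k}(\osc\geq m/4)\leq C\sqrt\delta$ by Lemma~\ref{lem:Equilibrium}. By Lemma~\ref{lem:Mixture}, the law of the configuration of $f_t$ is a mixture of the laws $P_t(\eta,\cdot)$. Thus $d(t)\geq1-C\sqrt\delta$.
\end{proof}

\subsection{The order of the mixing time and the absence of cutoff}\label{sec:Conclusion}

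\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Fix $q$. Then \eqref{eq:Asym} holds for all large $k$. So for any given $\delta\in(0,1]$, Theorem~\ref{thm:Uniform} applies to all $k\leq N/2$ outside a finite set which does not depend on $N$. For $k$ in this set, $t_*$ is a constant multiple of $N^2$, and we use Lemma~\ref{lem:Bounded}.

The upper bound in \eqref{eq:Main} follows from Corollary~\ref{cor:Gap} and the first term in the minimum in \eqref{eq:BoundedUp}. For the lower bound, choose $\delta$ with $1-C\sqrt\delta>\varepsilon$ in Theorem~\ref{thm:Uniform}. For each of the finitely many remaining values of $k$, use \eqref{eq:BoundedLow} with a sufficiently small $\theta$.

Finally, let $\delta\in(0,1]$ be arbitrary. By Theorem~\ref{thm:Uniform} and the second term in the minimum in \eqref{eq:BoundedUp}, there is some $\varepsilon_0=\varepsilon_0(\delta,q)>0$ such that $d(\delta t_*)<1-\varepsilon_0$ for all $N$ and all $k\leq N/2$. Hence $\tmix(1-\varepsilon)\leq\delta t_*$ for $\varepsilon\leq\varepsilon_0$. Together with the lower bound on $\tmix(1/4)$, this proves \eqref{eq:NoCutoff}.
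\end{proof}

\appendix

\section{A bounded number of particles}\label{sec:Bounded}

The following estimates are standard. We include them so that Theorem~\ref{thm:Main} is proved for all $k$.

\begin{lemma}\label{lem:Bounded}
For every $k\geq1$, there is a constant $C_k$ such that for all $q\in[0,1)$, $\theta>0$ and $N\geq2k$,
\begin{equation}\label{eq:BoundedUp}
d(\theta N^2)\leq\min\Big(C_k\theta^{-k/4},\ 1-\frac1{2+C_k\theta^{-k/2}}\Big).
\end{equation}
Moreover,
\begin{equation}\label{eq:BoundedLow}
\liminf_{N\to\infty}d(\theta N^2)\geq1-C_k\theta^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
The value of $C_k$ may change from line to line. Let $n=N-k+1$, and let $\nu$ be the uniform distribution on the box $[n]^k$. The Nash inequality for the box (see \cite{DSC}) states that all $g\colon[n]^k\to\R$ satisfy
\[
\Var_\nu(g)^{1+2/k}\leq C_k\,n^2\Big(n^{-k}\sum_{y\sim y'}(g(y)-g(y'))^2\Big)\lVert g\rVert_{L^1(\nu)}^{4/k},
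\]
where the sum runs over nearest neighbors. Map $y\in[n]^k$ to the configuration with particles at $y_{(i)}+i-1$ for $i\in[k]$, where $y_{(1)}\leq\dots\leq y_{(k)}$ are the sorted coordinates. This map is onto $\Omega_{N,k}$ and at most $k!$-to-one. It sends neighbors to configurations which differ by one jump. So the Dirichlet form $\mathcal E(f):=-\mu_{N,k}(f\mathcal Lf)$ satisfies
\[
\Var_{\mu_{N,k}}(f)^{1+2/k}\leq C_kN^2\,\mathcal E(f)\,\lVert f\rVert_{L^1(\mu_{N,k})}^{4/k}.
\]
Let $f_t$ be the density of $P_t(\eta,\cdot)$ with respect to $\mu_{N,k}$, and let $V(t)$ be its variance. Then $V'=-2\mathcal E(f_t)\leq-2V^{1+2/k}/(C_kN^2)$, and therefore $V(\theta N^2)\leq C_k\theta^{-k/2}$. By the Cauchy--Schwarz inequality, the total variation distance is at most $\sqrt V/2$. It also equals $1-\mu_{N,k}(\min(f_t,1))$, and the same inequality gives
\[
\mu_{N,k}\big(\min(f_t,1)\big)\geq\mu_{N,k}\Big(\frac{f_t}{1+f_t}\Big)\geq\frac1{\mu_{N,k}(f_t(1+f_t))}=\frac1{2+V}.
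\]
This proves \eqref{eq:BoundedUp}.

For \eqref{eq:BoundedLow}, let $r=\theta^{1/3}$. We may assume $r<1/(4k)$. Start the particles at the sites $\lfloor iN/k\rfloor$ for $i\in[k]$, and couple them with independent random walks until the first blocked jump. By Kolmogorov's maximal inequality, with probability at least $1-2k\theta/r^2=1-2kr$, every walk stays within distance $rN$ of its mean until time $\theta N^2$. On this event, no jump is blocked when $N$ is large, and a fixed interval of length $2rN$ contains a particle at time $\theta N^2$. Under $\mu_{N,k}$, this interval contains a particle with probability at most $k(2rN+1)/N$. This proves \eqref{eq:BoundedLow}.
\end{proof}

\end{document}
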